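\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\step}[1]{\textcircled{\small #1}}

\begin{document}

\title{Derandomizing Color Coding with Polynomial Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Color coding and its relatives are derandomized by perfect hash families and universal sets. The constructions of Naor, Schulman and Srinivasan (1995) have sizes $e^k k^{O(\log k)}\log n$ and $2^k k^{O(\log k)}\log n$, whereas random families need only a polynomial in place of $k^{O(\log k)}$. We close this gap. We give deterministic constructions of $(n,k)$-perfect hash families of size $e^k k^{O(1)}\log n$ and of $(n,k)$-universal sets of size $2^k k^{O(1)}\log n$, the latter extending to every fixed alphabet. Both sizes are optimal up to a factor polynomial in $k$, and both families are listed with polynomial delay in polynomial space. Hence a uniformly random coloring can be replaced by a deterministic one at a polynomial cost in both time and space. Our universal sets come from a list of $k^{O(1)}\log n$ binary $k\times n$ matrices such that every $k$ columns are linearly independent in at least one of them. For every fixed $\epsilon>0$, such a list can be computed in time $\OO^*(2^{\epsilon k})$.
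\end{abstract}

\section{Introduction}\label{sec:intro}

This paper determines, up to polynomial factors, what it costs to remove the randomness from color coding. We first recall the method and the earlier work on this question.

In the method of Alon, Yuster and Zwick~\cite{AYZ}, the elements of an $n$-element universe receive random colors from $\{1,\dots,k\}$, in the hope that an unknown $k$-element solution receives $k$ different colors. About $e^k$ trials are needed. In random separation~\cite{CCC}, each element receives a random bit, in the hope that $k$ unknown elements receive a prescribed pattern. Here about $2^k$ trials are needed. To make such an algorithm deterministic, one needs a list of colorings that contains a successful one for every possible solution. The lists for the two methods are called \emph{perfect hash families} and \emph{universal sets}.

The first constructions with a single-exponential dependence on $k$ had size $2^{O(k)}\log n$~\cite{SS,NN,AYZ}. Naor, Schulman and Srinivasan~\cite{NSS} obtained the correct bases, $e$ and $2$, with an additional factor $k^{O(\log k)}$. Their families are the textbook tool~\cite{Book}, they are still used in current work such as~\cite{Nederlof}, and to our knowledge the factor $k^{O(\log k)}$ has not been lowered since.

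Their construction needs exponential space. Gutin, Reidl, Wahlstr\"om and Zehavi~\cite{GRWZ} wanted deterministic algorithms that run in polynomial space. Building on~\cite{NSS} and on an idea of Fomin, Lokshtanov, Panolan and Saurabh~\cite{FLPS}, they listed perfect hash families with polynomial delay in polynomial space. In exchange, their additional factor is only bounded by $2^{o(k)}$.

We show that both superpolynomial factors are unnecessary. Table~\ref{tab:known} compares the bounds, and Section~\ref{sec:prelims} has the definitions.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
Reference & Perfect hash family & Universal set & Space\\
\midrule
Lower bounds \cite{FK,KS} & $e^k k^{-O(1)}$ & $\Omega(2^k)$ & \\
Random choice & $O(\sqrt{k}\,e^k)$ & $O(k2^k)$ & \\
\midrule
\cite{SS,NN,AYZ} & $2^{O(k)}$ & $2^{O(k)}$ & \\
Naor et al.\ \cite{NSS} & $e^k k^{O(\log k)}$ & $2^k k^{O(\log k)}$ & \emph{exp}\\
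Gutin et al.\ \cite{GRWZ} & $e^{k+o(k)}$ & & \emph{poly}\\
\midrule
This paper & $e^k k^{O(1)}$ & $2^k k^{O(1)}$ & \emph{poly}\\
\bottomrule
\end{tabular}
\caption{Sizes of the families, divided by $\log n$. The lower bounds hold when $n$ is large compared to $k$.}
\label{tab:known}
\end{table}

\paragraph{Perfect Hash Families}
Our first theorem concerns color coding itself.

\begin{theorem}\label{thm:hash}
There is a deterministic algorithm that, given $n\ge k\ge 2$, lists an $(n,k)$-perfect hash family of size $e^k k^{O(1)}\log n$ with polynomial delay and in polynomial space.
\end{theorem}

Gutin et al.\ also allow $\alpha k$ colors, where the number of trials is about $\tau(\alpha)^k$ for $\tau(\alpha)=(1-1/\alpha)^{\alpha-1}e$. For $\alpha>1$ our proof does not reach a polynomial overhead, but it improves on their $2^{o(k)}$.

\begin{proposition}\label{prop:alpha}
For every fixed rational $\alpha>1$, an $(n,k,\lfloor\alpha k\rfloor)$-splitter of size $\tau(\alpha)^k k^{O(\log k)}\log n$ can be listed deterministically with polynomial delay and in polynomial space.
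\end{proposition}

\paragraph{Universal Sets}
Our second theorem concerns random separation. For larger alphabets, universal sets are also known as covering arrays.

\begin{theorem}\label{thm:universal}
For every fixed integer $q\ge2$ there is a deterministic algorithm that, given $n\ge k\ge2$, lists an $(n,k,q)$-universal set of size $q^k k^{O(1)}\log n$ with polynomial delay and in polynomial space.
\end{theorem}

Theorem~\ref{thm:universal} follows from a statement in linear algebra. Over a field with at least $n$ elements, every $k$ columns of a $k\times n$ Vandermonde matrix are independent. Over a fixed finite field no single matrix has this property when $n$ is large. We show that a short list of matrices can take its place.

\begin{theorem}\label{thm:matrices}
Fix a prime power $q$ and a real $\epsilon>0$. Given $n\ge k\ge2$, one can compute deterministically, in time $2^{\epsilon k}n^{O(1)}$ and polynomial space, a list of $k^{O(1)}\log n$ matrices in $\F_q^{k\times n}$ with the following property. For every $k$-set $S\subseteq[n]$, the columns indexed by $S$ are linearly independent in some matrix of the list.
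\end{theorem}

Lists of this kind are essentially the covering perfect hash families of Sherwood, Martirosyan and Colbourn~\cite{SMC}, and their use for building covering arrays is standard. For $q=2$, such a list replaces the random vectors in the group algebra method of Koutis~\cite{Koutis}. It does not address the cancellation between different solutions in that method.

\paragraph{Consequences}
Running an algorithm once for each member of our families gives the following. The notation $\OO^*$ suppresses polynomial factors.

\begin{corollary}\label{cor:derand}
Let $\mathcal A$ be a deterministic algorithm that takes an instance and a coloring of $[n]$, runs in time $T$, and never accepts a no-instance.
\begin{itemize}
\item[(i)] Suppose that every yes-instance has a $k$-set $S\subseteq[n]$ such that $\mathcal A$ accepts for all colorings $[n]\to[k]$ that are injective on $S$. Then the problem is solvable deterministically in time $\OO^*(e^kT)$.
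\item[(ii)] Let $q$ be fixed. Suppose that every yes-instance has a $k$-set $S\subseteq[n]$ and a map $S\to[q]$ such that $\mathcal A$ accepts for all colorings $[n]\to[q]$ that extend this map. Then the problem is solvable deterministically in time $\OO^*(q^kT)$.
\end{itemize}
In both cases the space exceeds that of $\mathcal A$ by a polynomial.
\end{corollary}

Up to polynomial factors, these are the running times of the corresponding randomized algorithms. For example, the $\OO^*((2e)^{k+o(k)})$ bounds in~\cite{GRWZ} become $\OO^*((2e)^k)$. We stress that our results concern the derandomization tools and do not lower the base of any exponential. For the particular problems of~\cite{GRWZ}, smaller bases are known through other methods~\cite{Brand,Pratt}.

Section~\ref{sec:prelims} fixes the notation. Section~\ref{sec:approach} explains the approach and proves three lemmas that both constructions use. Section~\ref{sec:hash} proves Theorem~\ref{thm:hash} and Proposition~\ref{prop:alpha}, and Section~\ref{sec:universal} proves Theorems~\ref{thm:universal} and~\ref{thm:matrices}. Section~\ref{sec:discussion} lists what remains open.

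\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$, and $\log$ is the binary logarithm. Families may contain repeated members, and their sizes count repetitions. We use Stirling's inequality $z!\ge\sqrt{2\pi z}\,(z/e)^z$.

\paragraph{Splitters and Universal Sets}
We only need splitters with at least $k$ colors.

\begin{definition}
For $t\ge k$, an \emph{$(n,k,t)$-splitter} is a family of functions $[n]\to[t]$ such that every $k$-subset of $[n]$ is mapped injectively by some member. An \emph{$(n,k)$-perfect hash family} is an $(n,k,k)$-splitter.
\end{definition}

\begin{definition}
An \emph{$(n,k,q)$-universal set} is a family of functions $[n]\to[q]$ such that, for every $k$-set $S\subseteq[n]$, every function $S\to[q]$ is the restriction of some member. For $q=2$ it is called an \emph{$(n,k)$-universal set}.
\end{definition}

\paragraph{Reducing the Universe}
The following is the only earlier construction that we use.

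\begin{proposition}[\cite{NSS}; see also \cite{AYZ}]\label{prop:square}
An $(n,k,k^2)$-splitter of size $k^{O(1)}\log n$ can be constructed deterministically in time $k^{O(1)}n\log n$.
\end{proposition}

Put $N=k^2$. Suppose that we have a splitter, a universal set, or a list of matrices for the universe $[N]$. We compose each of its members with each member $h$ of the family in Proposition~\ref{prop:square}. For a matrix, this means that the new column $v$ is the old column $h(v)$. The result is an object of the same kind for $[n]$, larger by a factor $k^{O(1)}\log n$. So it suffices to prove our results for the universe $[N]$.

We may also assume that $k$ exceeds any given constant. For bounded $k$ we take all functions on $[N]$, or all $k\times N$ matrices.

\paragraph{Delay}
Each of our algorithms for $[N]$ spends at most $2^{\epsilon k}$ steps on searching, for an $\epsilon>0$ of our choice, and in addition $k^{O(1)}$ steps per member. During the search we output a fixed function after every step. This makes the delay polynomial and adds at most $2^{\epsilon k}$ members, which does not affect the stated sizes when $\epsilon$ is small.

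\paragraph{Parameters}
Let $\lambda\ge1$ be a constant, to be chosen large. Let $\ell$ be the power of two with $\lambda\log k\le\ell<2\lambda\log k$, and put $s=k/\ell$. We use two facts throughout:
\[
  2^{O(\ell)}=k^{O(\lambda)}
  \qquad\text{and}\qquad
  2^{O(s\log k)}=2^{O(k/\lambda)}.
\]
The constants hidden in $O(k/\lambda)$ never depend on $\lambda$. Let $Q$ be the least power of two with $Q\ge N$, and regard $[N]$ as a subset of $\F_Q$. Every finite field that we use has $2^{O(k/\lambda)}$ elements. So it can be constructed by exhaustive search within our time and space bounds.

\section{Our Approach}\label{sec:approach}

Like Naor et al.~\cite{NSS}, we cut the unknown $k$-set into $\ell=\Theta(\log k)$ blocks, which are small enough for exhaustive search. Their construction loses a factor $k^{O(1)}$ per block, for two reasons. It has to find a partition into blocks of prescribed sizes, and its family for one block has to work for every possible content of that block. We lose only a constant factor per block, and hence $k^{O(1)}$ in total. There are four steps.

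\begin{itemize}
\item[\step{1}] \textbf{Approximate Partition}\\
We partition $[N]$ by a pairwise independent hash function. The block sizes are then $s$ with a typical error of $\sqrt s$, so there are $(O(\sqrt s))^\ell$ possible size vectors.

\item[\step{2}] \textbf{Local Solutions}\\
For a single block we use a random construction that is determined by a short seed. Its waste on a given block is measured by a \emph{cost}, which has an exponential tail.

\item[\step{3}] \textbf{A Common Seed}\\
Exhaustive search yields $O(k)$ seeds on which every possible block has constant average cost. One of these seeds then has total cost $O(\ell)$ on the actual blocks, although it may be bad for a few of them.

\item[\step{4}] \textbf{Paying for the Sizes}\\
It remains to cancel the factor $\sqrt s$ per block from Step~\step{1}. For perfect hashing, this factor is exactly the one that Stirling's formula gives back. For universal sets nothing is given back, and we avoid guessing the sizes exactly. We guess each size up to a small constant fraction of $\sqrt s$, and a few rows shared by all blocks absorb the errors. The errors are just small enough for the shared rows to be found by a second exhaustive search.
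\end{itemize}

Several ingredients are classical. The local solutions use two-point sampling~\cite{CG} and universal hashing~\cite{CW}, and the search uses a pessimistic estimator~\cite{Raghavan}. Reusing one seed in many places is familiar from Nisan's generator~\cite{Nisan}. The combination of local and shared rows resembles the local and global parities of maximally recoverable codes~\cite{GHJY}.

The first two lemmas carry out Step~\step{1}.

\begin{lemma}\label{lem:blocks}
In time $k^{O(1)}$ we can compute a family $\mathcal G$ of at most $4N^2$ maps $[N]\to[\ell]$ with the following property. For every $k$-set $S\subseteq[N]$ there is $g\in\mathcal G$ such that the numbers $k_j=|S\cap g^{-1}(j)|$ satisfy
\begin{equation}\label{eq:sizes}
  \sum_{j=1}^{\ell}|k_j-s|\le\ell\sqrt s
  \qquad\text{and}\qquad
  s/2\le k_j\le 2s\quad\text{for all } j\in[\ell].
\end{equation}
\end{lemma}
\begin{proof}
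For $a,b\in\F_Q$, let $g(v)$ be given by the first $\log\ell$ bits of $av+b$. There are $Q^2\le4N^2$ such maps. For a random one, the values $g(v)$ are uniform and pairwise independent. So each $k_j$ has mean $s$ and variance at most $s$, and some $g$ satisfies $\sum_j(k_j-s)^2\le\ell s=k$. The Cauchy--Schwarz inequality gives the first bound. The second holds because $|k_j-s|\le\sqrt k\le s/2$ for large $k$.
\end{proof}

\begin{lemma}\label{lem:count}
For reals $\sigma$ and $R\ge1$, at most $(11R)^\ell$ vectors $y\in\Z^\ell$ satisfy $\sum_j|y_j-\sigma|\le\ell R$.
\end{lemma}
\begin{proof}
Every such vector satisfies $e^{\ell}\prod_j e^{-|y_j-\sigma|/R}\ge1$. Moreover,
\[
  \sum_{y\in\Z}e^{-|y-\sigma|/R}\le\frac{2}{1-e^{-1/R}}\le4R,
\]
since $1-e^{-x}\ge x/2$ for $0\le x\le1$. Summing the first inequality over the vectors shows that there are at most $(4eR)^\ell$ of them.
\end{proof}

The next lemma carries out Step~\step{3}.

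\begin{lemma}[Common seed]\label{lem:seed}
Let $\Omega$ be a finite set of \emph{seeds}, let $\TT$ be a finite set of at least two \emph{tests}, and let $c\colon\Omega\times\TT\to\Z_{\ge0}$. Suppose that, for $\omega$ uniform in $\Omega$,
\begin{equation}\label{eq:tail}
  \Pr[c(\omega,T)>i]\le4^{-i}
  \qquad\text{for all } T\in\TT \text{ and all integers } i\ge0.
\end{equation}
Put $d=\lceil\log|\TT|\rceil$. Then there are seeds $\omega_1,\dots,\omega_d$ such that, for any tests $T_1,\dots,T_r$, some $\omega_h$ satisfies
\[
  \sum_{j=1}^r c(\omega_h,T_j)\le3r.
\]
They can be found by running through $\Omega\times\TT$ a total of $d$ times and evaluating $c$ at most $d$ times per pair. Apart from the evaluations, only the seeds and a constant number of integers with $O(d\,(1+\max c))$ bits are stored.
\end{lemma}
\begin{proof}
By \eqref{eq:tail}, every test $T$ satisfies
\[
  \E\,2^{c(\omega,T)}=1+\sum_{i\ge0}2^i\Pr[c(\omega,T)>i]\le3.
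\]
For $h\ge0$ let $\Phi_h=\sum_{T\in\TT}2^{c(\omega_1,T)+\dots+c(\omega_h,T)}$. Given $\omega_1,\dots,\omega_{h-1}$, choose $\omega_h$ to minimize $\Phi_h$. Comparison with a random choice gives $\Phi_h\le3\Phi_{h-1}$. Hence $\Phi_d\le4^d|\TT|\le2^{3d}$, and every test $T$ satisfies $\sum_{h=1}^d c(\omega_h,T)\le3d$. We sum this inequality over $T_1,\dots,T_r$ and take the best $h$. Each $\Phi_h$ is accumulated one test at a time, which gives the bounds on the resources.
\end{proof}

\section{Perfect Hash Families}\label{sec:hash}

We prove Theorem~\ref{thm:hash} and Proposition~\ref{prop:alpha} together. Fix a rational $\alpha\ge1$. For an integer $z$ with $s/2\le z\le2s$, put
\[
  t_z=\lfloor\alpha z\rfloor,\qquad
  p_z=\prod_{i=0}^{z-1}\Bigl(1-\frac{i}{t_z}\Bigr),\qquad
  M_z=\lceil 2/p_z\rceil .
\]
Thus $p_z$ is the probability that a uniformly random function into $[t_z]$ is injective on a given $z$-set. The following lemma says that about $1/p_z$ functions per block suffice, if the waste is measured over all blocks together.

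\begin{lemma}\label{lem:lists}
In time $2^{O(k/\lambda)}$ and space $k^{O(1)}$ we can compute a set $\Omega_0$ of $O(k)$ seeds with the following properties.
\begin{itemize}
\item[(i)] Each $\omega\in\Omega_0$ and each integer $z\in[s/2,2s]$ define a sequence of functions $f^\omega_{z,1},f^\omega_{z,2},\dots$ from $[N]$ to $[t_z]$. The $i$th function is computable in time $(k+\log i)^{O(1)}$.
\item[(ii)] Let $T_1,\dots,T_\ell\subseteq[N]$ have sizes $z_1,\dots,z_\ell\in[s/2,2s]$. Then there are $\omega\in\Omega_0$ and integers $c_1,\dots,c_\ell\ge0$ with $\sum_jc_j\le3\ell$ such that, for each $j$, some $f^\omega_{z_j,i}$ with $i\le4^{c_j}M_{z_j}$ is injective on $T_j$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $h=\lceil2s\rceil$, and let $\K$ be the field with $Q^h$ elements. Identify each $x\in\K$, through its binary representation, with a polynomial $P_x$ over $\F_Q$ of degree less than $h$. Reading the elements of $\F_Q$ as the integers $0,\dots,Q-1$, define
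\[
  F_{x,z}(v)=1+\bigl(P_x(v)\bmod t_z\bigr).
\]

Fix a set $T\subseteq[N]$ of size $z\in[s/2,2s]$, and call $x$ \emph{good} if $F_{x,z}$ is injective on $T$. For uniform $x$, the values $P_x(v)$ with $v\in T$ are uniform and independent. Each residue modulo $t_z$ has probability at least $(1-t_z/Q)/t_z$. So the fraction $p$ of good elements satisfies
\[
  p\ \ge\ p_z\Bigl(1-\frac{t_z}{Q}\Bigr)^z
   \ \ge\ p_z\Bigl(1-\frac{4\alpha s^2}{k^2}\Bigr)
   \ \ge\ \frac{p_z}2\ \ge\ \frac1{M_z}
\]
for large $k$.

Let $\xi_1,\xi_2,\dots$ run through $\K$ in lexicographic order, and repeat periodically. A seed is a pair $\omega=(a,b)\in\K\times(\K\setminus\{0\})$. We put $x_i=a+b\xi_i$ and $f^\omega_{z,i}=F_{x_i,z}$, which gives (i). For every seed, the first $|\K|$ terms $x_i$ exhaust $\K$, so a good one exists. Let $c(\omega,T)$ be the least integer $c\ge0$ such that one of the first $4^cM_z$ terms is good.

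We verify \eqref{eq:tail}. Let $m\le|\K|$, and let $X$ be the number of good elements among $x_1,\dots,x_m$ for a uniform seed. Any two of these terms form a uniformly random ordered pair of distinct elements of $\K$. So the events that they are good have nonpositive covariance. Hence $\E X=mp$ and $\operatorname{Var}X\le mp$, and Chebyshev's inequality gives $\Pr[X=0]\le1/(mp)$. For $m>|\K|$ the probability of seeing no good term is zero. Taking $m=4^iM_z$, we obtain $\Pr[c(\omega,T)>i]\le4^{-i}$.

Now apply Lemma~\ref{lem:seed}, with all subsets of $[N]$ of size in $[s/2,2s]$ as tests. The number of tests, the number of seeds, and the time to evaluate one cost are all $2^{O(s\log k)}=2^{O(k/\lambda)}$. Each cost is at most $\log|\K|=O(k)$ and can be evaluated in space $k^{O(1)}$. We obtain $O(k)$ seeds, and (ii) holds with $c_j=c(\omega,T_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hash} and Proposition~\ref{prop:alpha}]
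We run through all of the following choices:
\begin{itemize}
\item a map $g\in\mathcal G$ from Lemma~\ref{lem:blocks};
\item a vector $(z_1,\dots,z_\ell)$ of integers that has sum $k$ and satisfies \eqref{eq:sizes} in place of $(k_1,\dots,k_\ell)$;
\item a seed $\omega\in\Omega_0$ from Lemma~\ref{lem:lists};
\item integers $c_1,\dots,c_\ell\ge0$ with sum at most $3\ell$;
\item indices $i_j\in[4^{c_j}M_{z_j}]$ for $j\in[\ell]$.
\end{itemize}
For each choice we output the function
\[
  f(v)=t_{z_1}+\dots+t_{z_{j-1}}+f^\omega_{z_j,i_j}(v),
  \qquad\text{where } j=g(v).
\]
Different blocks receive disjoint ranges of colors. The total number of colors is $\sum_jt_{z_j}\le\lfloor\alpha k\rfloor$.

Let $S\subseteq[N]$ be a $k$-set. Take $g$ from Lemma~\ref{lem:blocks}, and put $T_j=S\cap g^{-1}(j)$ and $z_j=|T_j|$. Lemma~\ref{lem:lists}(ii) provides the remaining choices so that $f$ is injective on every $T_j$, and hence on $S$. So the family is a splitter.

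Let us count its members. There are at most $(11\sqrt s)^\ell$ vectors $z$ by Lemma~\ref{lem:count}. There are $\binom{4\ell}{\ell}\le2^{4\ell}$ vectors $c$, and each has $\prod_j4^{c_j}\le2^{6\ell}$. The size of the family is therefore at most
\begin{equation}\label{eq:total}
  k^{O(1)}\cdot(11\sqrt s)^\ell\cdot2^{10\ell}\cdot\max_z\prod_{j=1}^\ell M_{z_j}.
\end{equation}

Suppose first that $\alpha=1$. Stirling's inequality gives $p_z=z!/z^z\ge\sqrt{2\pi z}\,e^{-z}$. Hence, for $z\ge s/2$,
\[
  M_z\le\frac3{p_z}\le\frac{3e^z}{\sqrt{\pi s}}\le\frac{2e^z}{\sqrt s}.
\]
The powers of $\sqrt s$ in \eqref{eq:total} cancel. Since $\sum_jz_j=k$, the size is at most
\[
  k^{O(1)}\cdot22^\ell\cdot2^{10\ell}\cdot e^k=e^kk^{O(\lambda)}.
\]

Suppose next that $\alpha>1$. For $0\le i<z$ we have $i/t_z\le(i+1)/(t_z+1)\le(i+1)/(\alpha z)$. Hence
\[
  p_z\ge\prod_{i=1}^{z}\Bigl(1-\frac{i}{\alpha z}\Bigr)
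     \ge\Bigl(1-\frac1\alpha\Bigr)\exp\Bigl(z\int_0^1\ln(1-x/\alpha)\,dx\Bigr)
     =\Bigl(1-\frac1\alpha\Bigr)\tau(\alpha)^{-z},
\]
where the second inequality uses that the integrand is decreasing. So $M_z=O(\tau(\alpha)^z)$, and \eqref{eq:total} is at most $\tau(\alpha)^kk^{O(\log k)}$.

Computing $\Omega_0$ takes time $2^{O(k/\lambda)}$. The admissible vectors $z$ and $c$ are found by inspecting $k^{O(\log k)}$ candidates. We fix $\lambda$ so large that these searches take at most $e^k$ steps if $\alpha=1$, and at most $\tau(\alpha)^k$ steps otherwise. This is possible because $\tau(\alpha)>1$. All counters have $k^{O(1)}$ bits, and each member is computed in time $k^{O(1)}$. The remarks in Section~\ref{sec:prelims} now give polynomial delay and the extension from $[N]$ to $[n]$.
\end{proof}

\section{Universal Sets}\label{sec:universal}

A random function takes prescribed values on a $z$-set with probability exactly $q^{-z}$. So the cancellation of the previous section is not available, and we use linear algebra instead. Until the last proof of this section, $q$ is a fixed prime power.

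We start with the local solutions. Identify $\F_q^w$, as a vector space, with the field $\K$ of order $q^w$. For $\omega\in\K\setminus\{0\}$ and an integer $i$, let $L_{\omega,i}(x)$ consist of the first $i$ coordinates of $\omega x$. This means all coordinates if $i\ge w$, and none if $i\le0$. Each $L_{\omega,i}$ is $\F_q$-linear.

For a subspace $W\subseteq\F_q^w$ of dimension $z$, let $c(\omega,W)$ be the least integer $c\ge0$ such that
\begin{itemize}
\item[(a)] the restriction of $L_{\omega,z+2c+1}$ to $W$ is injective, and
\item[(b)] the restriction of $L_{\omega,z-2c-1}$ to $W$ is surjective.
\end{itemize}
Both conditions hold for $c=w$, and both are preserved when $c$ increases. The cost $c(\omega,W)$ is computed by Gaussian elimination.

\begin{lemma}\label{lem:rows}
For uniform $\omega\in\K\setminus\{0\}$, we have $\Pr[c(\omega,W)>i]\le4^{-i}$ for every integer $i\ge0$.
\end{lemma}
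\begin{proof}
Put $a=2i+1$. It suffices to show that each condition fails for $c=i$ with probability at most $q^{-a}$, because $2q^{-a}\le4^{-i}$.

For (a) we may assume that $z+a<w$. If $x\ne0$, then $\omega x$ is uniform among the nonzero vectors. So its first $z+a$ coordinates vanish with probability at most $q^{-z-a}$. A union bound over the nonzero $x\in W$ gives $q^{-a}$.

For (b) we may assume that $z>a$. Surjectivity fails exactly when some nonzero linear functional $\varphi$ of the first $z-a$ coordinates vanishes on $\omega W$. Fix such a nonzero functional $\varphi$. The map that sends $\omega$ to the functional $x\mapsto\varphi(\omega x)$ is linear and injective, so it is a bijection from $\K$ to its dual space. Thus $x\mapsto\varphi(\omega x)$ is a uniformly random nonzero functional, and it vanishes on $W$ with probability at most $q^{-z}$. A union bound over the fewer than $q^{z-a}$ functionals $\varphi$ gives $q^{-a}$.
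\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrices}]
We construct $k^{O(1)}$ matrices in $\F_q^{k\times N}$. The block sizes will be guessed with precision
\[
  \rho=\bigl\lceil\sqrt{s/\lambda}\,\bigr\rceil .
\]
For large $k$ we have $6\ell+1\le\rho\le2\sqrt{s/\lambda}$ and $2\rho\le s/2$.

\medskip\noindent\emph{Seeds for the local rows.}
Take a Vandermonde matrix with $\lceil2s\rceil$ rows and $N$ columns over the extension of $\F_q$ of degree $\lceil\log_qN\rceil$, and expand its entries over $\F_q$. This gives vectors $b_1,\dots,b_N\in\F_q^w$ such that any set of at most $2s$ of them is linearly independent. Here $w=O(s\log k)$, and $w\ge2s+3\rho$ for large $k$.

For $T\subseteq[N]$ with $|T|\le2s$, let $W_T$ be the span of the vectors $b_v$ with $v\in T$. By Lemma~\ref{lem:rows}, we may apply Lemma~\ref{lem:seed} with these sets $T$ as tests and with the costs $c(\omega,W_T)$. In time $2^{O(k/\lambda)}$ we obtain a set $\Omega_1$ of $O(k)$ seeds.

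\medskip\noindent\emph{Seeds for the shared rows.}
Write $\F_q^{3\rho\ell}$ as a direct sum of $\ell$ \emph{slots}, each a copy of $\F_q^{3\rho}$. We use the maps of Lemma~\ref{lem:rows} again, now in dimension $3\rho\ell$, and denote them by $L'_{\omega',i}$.

The tests are the subspaces $R=R_1\oplus\dots\oplus R_\ell$, where $R_j$ is a subspace of slot $j$. We enumerate them, with repetitions, as $\ell$-tuples of $3\rho\times3\rho$ generator matrices. Their number is
\begin{equation}\label{eq:tests}
  q^{9\rho^2\ell}\le q^{36k/\lambda}.
\end{equation}
There are fewer than $q^{3\rho\ell}$ seeds. So Lemma~\ref{lem:seed} runs in time $2^{O(k/\lambda)}$ and returns a set $\Omega_2$ of $O(k)$ seeds. By the case $r=1$ of that lemma, every test $R$ has cost at most $3$ for some $\omega'\in\Omega_2$. For this seed, $L'_{\omega',\dim R+7}$ is injective on $R$.

\medskip\noindent\emph{The matrices.}
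We run through all of the following choices:
\begin{itemize}
\item a map $g\in\mathcal G$ from Lemma~\ref{lem:blocks};
\item seeds $\omega\in\Omega_1$ and $\omega'\in\Omega_2$;
\item multiples $m_1,\dots,m_\ell$ of $\rho$ in $[0,2s]$ such that $\sum_j|m_j-s|\le\ell(\sqrt s+2\rho)$ and such that $D=k-\sum_jm_j$ satisfies $0\le D<2\rho\ell$;
\item a $D$-element set $J\subseteq[D+7]$.
\end{itemize}
Note that $D+7\le3\rho\ell$. For $x\in\F_q^w$, let $E_j(x)\in\F_q^{3\rho\ell}$ be the vector that has the coordinates $m_j+1,\dots,m_j+3\rho$ of $\omega x$ in slot $j$, and zeros in the other slots.

The matrix of a choice has $\ell$ groups of \emph{local rows}, with $m_j$ rows in group $j$, and $D$ \emph{shared rows}. It thus has exactly $k$ rows. If $g(v)=j$, then column $v$ consists of
\begin{itemize}
\item the vector $L_{\omega,m_j}(b_v)$ in group $j$, and zeros in the other groups;
\item the coordinates in $J$ of $L'_{\omega',D+7}(E_j(b_v))$ in the shared rows.
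\end{itemize}

To count the vectors $m$, apply Lemma~\ref{lem:count} to $m/\rho$. Since $\sqrt s/\rho\le\sqrt\lambda$, there are at most $(11(\sqrt\lambda+2))^\ell$ of them, which is $k^{O(1)}$ for fixed $\lambda$. There are $\binom{D+7}{7}=k^{O(1)}$ sets $J$. So we output $k^{O(1)}$ matrices. The admissible vectors $m$ are found by inspecting $k^{O(\log k)}$ candidates. The total time is $2^{O(k/\lambda)}$, which is at most $2^{\epsilon k}$ if we fix $\lambda$ large enough, and the space is $k^{O(1)}$.

\medskip\noindent\emph{Correctness.}
Let $S\subseteq[N]$ be a $k$-set. Take $g$ from Lemma~\ref{lem:blocks}, and put $T_j=S\cap g^{-1}(j)$, $k_j=|T_j|$ and $W_j=W_{T_j}$. Then $\dim W_j=k_j$. Let $m_j$ be the multiple of $\rho$ with
\[
  \rho\le k_j-m_j<2\rho .
\]
By \eqref{eq:sizes}, the vector $m$ is among our choices.

Some $\omega\in\Omega_1$ satisfies $\sum_jc(\omega,W_j)\le3\ell$. In particular, $2c(\omega,W_j)+1\le6\ell+1\le\rho$ for every $j$. Since $m_j\le k_j-\rho$, condition (b) shows that $L_{\omega,m_j}$ maps $W_j$ onto $\F_q^{m_j}$. Hence
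\[
  U_j=\{x\in W_j: L_{\omega,m_j}(x)=0\}
\]
has dimension $k_j-m_j$. Since $m_j+3\rho\ge k_j+\rho$, condition (a) shows that $L_{\omega,m_j+3\rho}$ is injective on $W_j$. Hence $E_j$ is injective on $U_j$.

It follows that $R=E_1(U_1)\oplus\dots\oplus E_\ell(U_\ell)$ is one of the tests for the shared rows, and that $\dim R=\sum_j(k_j-m_j)=D$. Choose $\omega'\in\Omega_2$ so that $L'_{\omega',D+7}$ is injective on $R$. A matrix of rank $D$ has $D$ independent rows, so we can choose $J$ such that the coordinates in $J$ alone define an injective map on $R$.

Consider the matrix of these choices. Suppose that a linear combination of its columns in $S$, with coefficients $a_v$, is zero. Put $x_j=\sum_{v\in T_j}a_vb_v\in W_j$. The local rows of group $j$ say that $x_j\in U_j$. So $\sum_jE_j(x_j)$ lies in $R$, and the shared rows say that this vector is zero. The summands occupy different slots, so $E_j(x_j)=0$ for every $j$, and hence $x_j=0$. The vectors $b_v$ with $v\in T_j$ are independent, so all $a_v$ vanish. Thus the columns in $S$ are linearly independent. Proposition~\ref{prop:square} extends the result from $[N]$ to $[n]$.
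\end{proof}

The choice of $\rho$ has to meet two opposing requirements. The number of guesses is polynomial because $\rho=\Omega(\sqrt s)$. The second search is affordable, by \eqref{eq:tests}, because $\rho^2\ell$ is a small fraction of $k$.

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
First let $q$ be a prime power, and identify $[q]$ with $\F_q$. Compute the $k^{O(1)}$ matrices for the universe $[N]$ with $\epsilon=1/2$. For each matrix $A$, output the $q^k$ row vectors $yA$ with $y\in\F_q^k$. If the columns of $A$ in $S$ are independent, then the restriction of $yA$ to $S$ takes every value in $\F_q^S$. So we obtain an $(N,k,q)$-universal set of size $q^kk^{O(1)}$.

In general, write $q=q_1\cdots q_r$ as a product of prime powers, and identify $[q]$ with $[q_1]\times\dots\times[q_r]$. Take an $(N,k,q_i)$-universal set for each $i$, and output all functions $v\mapsto(f_1(v),\dots,f_r(v))$, where $f_i$ is a member of the $i$th set. This family is universal. Its size is $q^kk^{O(1)}$, because $r$ is a constant.

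In both cases we store only the matrices and a constant number of counters. The remarks in Section~\ref{sec:prelims} give polynomial delay and the extension to $[n]$.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that perfect hash families and universal sets can be constructed deterministically with the sizes given by the probabilistic method, up to a factor polynomial in $k$, and that polynomial space suffices for this. The degree of the polynomial in our proofs is large, and we did not try to optimize it.

We close with two questions. First, our two ways of paying for the block sizes are special. One needs every color to be used, and the other needs linear constraints. We do not know how to obtain polynomial overhead for splitters with $\alpha k$ colors when $\alpha>1$, or for universal sets that imitate a biased coin. Both would follow from a general way of combining $\Theta(\log k)$ local solutions whose sizes are known only approximately.

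Second, the seeds on which our families are built have polynomially many bits, but finding them takes time $2^{\epsilon k}$. This is harmless whenever the whole family is used. Can they be found in polynomial time?

\end{document}
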